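\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F_2}

\begin{document}

\title[Hadamard quantum groups]{Undecidability and rigidity for Hadamard quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex Hadamard matrix produces a quantum permutation group, a random walk on its dual, and a hyperfinite subfactor. We prove that no algorithm decides whether two Hadamard matrices with entries $\pm1,\pm i$ have the same quantum group, the same Kesten measure, or isomorphic subfactors. This holds even when the quantum groups are known to be coamenable. The same construction gives a Hadamard matrix of size $256$ whose discrete quantum group is infinite and has property (T).
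\end{abstract}

\maketitle

\section*{Introduction}

A complex Hadamard matrix is a matrix $H\in M_N(\mathbb C)$ with entries of modulus $1$ and orthogonal rows. Three closely related objects are attached to it:
\begin{enumerate}
\item A quantum permutation group $G_H\subset S_N^+$, defined by an inner faithful matrix model. Its dual is a linear quantum group in the sense of \cite{bb2}.

\item The Kesten measure $\mu_H$, which is the law of the main character of $G_H$, and describes the random walk on $\widehat{G}_H$.

\item An irreducible subfactor $R_H\subset R$ of the hyperfinite ${\rm II}_1$ factor, of index $N$, known as the spin model subfactor. See \cite{jon}, \cite{jsu}.
\end{enumerate}

The central problem, going back to Jones, is to determine these objects from $H$. Each moment of $\mu_H$ can be found by linear algebra, and the difficulty is to control all the moments together. For the deformed tensor products of Fourier matrices, the subfactors were described by Burstein \cite{bur}, and the generic quantum groups and measures by Banica and Bichon \cite{bb2}. The answers involve virtually abelian groups, and are amenable. More recently, Bisch and Nicoara \cite{bni} showed that real Hadamard matrices of size $N\equiv4\pmod 8$, $N>4$, have Temperley-Lieb standard invariant.

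One may hope for a general solution, at least in the amenable case, where the standard invariant classifies the subfactor by Popa's theorem. Our main result is that there is no algorithmic one:

\medskip

\noindent {\bf Theorem A.} {\em From a two-counter machine one can compute two Hadamard matrices $H,H'$ of the same size, with entries $\pm1,\pm i$ and with $G_H,G_{H'}$ coamenable, such that:
\begin{enumerate}
\item If the machine does not halt, then $G_H=G_{H'}$, and the two subfactors are isomorphic.

\item If the machine halts, then $\mu_H\neq\mu_{H'}$, and the two subfactors are not isomorphic.
\end{enumerate}
In particular, the isomorphism problem for amenable spin model subfactors is undecidable.}

\medskip

The construction also reaches the opposite extreme from amenability:

\medskip

\noindent {\bf Theorem B.} {\em There is an explicit Hadamard matrix $H$ of size $256$, with entries $\pm1,\pm i$, such that $\widehat{G}_H$ is infinite and has property} (T). {\em Its subfactor has infinite depth, and its standard invariant has property} (T).

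\medskip

Undecidability is known for quantum permutation groups defined by generators and relations, see van Dobben de Bruyn and Slofstra \cite{dsl} for the quantum automorphism groups of graphs. Our input is a finite dimensional model instead. For general models, the subgroups of $F_2\times F_2\subset U_4$ studied by Mihailova \cite{mih} are a natural source of undecidable questions. These do not give Hadamard models, and they are not amenable. Amenability matters here, because it is what allows us to pass from the invariants to the subfactors themselves.

Property (T) is known for other subfactors and quantum groups built from Kazhdan groups, see \cite{bpo}, \cite{fmp}, \cite{vva}. We know of no earlier infinite example coming from a Hadamard matrix.

Our matrices are generalized tensor products of Fourier matrices, in the sense of Hosoya and Suzuki \cite{hsu}. After a Fourier transform their models become permutation biunitaries, as in \cite{ksu}, or equivalently bireversible automata, as in \cite{gmo}, where Kazhdan groups already appear. We choose the automata so that they compute the coefficients of a Magnus expansion. The encoding of counter machines in modules over solvable groups follows an idea of Kharlampovich \cite{kha}; see also \cite{gra} for products of lamplighter groups.

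Section 1 expresses the moments of $\mu_H$ as numbers of orbits, and section 2 introduces the models that we use. Theorem A is proved in sections 3-4, and Theorem B in section 5.

\section{Hadamard models}

Given a Hadamard matrix $H\in M_N(\mathbb C)$, the rank one projections
$$(U_{rr'})_{cc'}=\frac{1}{N}\cdot\frac{H_{rc}H_{r'c'}}{H_{rc'}H_{r'c}}$$
define a representation of $C(S_N^+)$. Its Hopf image \cite{bb1} is written $\pi:C(G_H)\to M_N(\mathbb C)$, $u_{rr'}\to U_{rr'}$. We let $\mathcal O(G_H)$ be the $*$-algebra generated by the $u_{rr'}$, and $\pi^{\otimes m}$ be the tensor powers of $\pi$, with $\pi^{\otimes0}$ the counit. The measure $\mu_H$ is the law of $\chi=\sum_ru_{rr}$ for the Haar state, and $c_p(H)=\dim Fix(u^{\otimes p})$ are its moments.

We will use the following known results:

\begin{proposition}\label{known}
Let $(T_p)_{r_1\ldots r_p,r_1'\ldots r_p'}=tr(U_{r_1r_1'}\ldots U_{r_pr_p'})$.
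\begin{enumerate}
\item We have $Fix(u^{\otimes p})=\ker(T_p-1)$, and these spaces determine $G_H\subset S_N^+$. The representations $\pi^{\otimes m}$ separate the points of $\mathcal O(G_H)$.

\item These spaces form a subalgebra of the spin planar algebra, which is the standard invariant of $R_H\subset R$.

\item $G_H$ is coamenable if and only if $\limsup c_p(H)^{1/p}=N$, if and only if the principal graph of $R_H\subset R$ has square norm $N$.

\item Two irreducible finite index inclusions of hyperfinite ${\rm II}_1$ factors, whose principal graphs have square norm equal to the index, are isomorphic if and only if their standard invariants are.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The Haar state is faithful on $\mathcal O(G_H)$, and is the Ces\`aro limit of the states $tr\circ\pi^{\otimes m}$. The values of these states on the monomials of degree $p$ are the entries of $T_p^m$. See \cite[Proposition 1.5]{bb2}. Together with Tannakian duality, this gives the assertions.

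(2) See \cite{ba2}, \cite{bbs}, and \cite[Section 2.11]{jon}. The two usual conventions for $R_H$ differ by $H\to H^t$, and we use the one for which this statement holds.

(3) This is the Kesten criterion, see \cite{ba1}.

(4) This is Popa's classification theorem. See \cite{po1} for the strongly amenable case, and \cite[Section 7]{po2}, as well as \cite{tom}, for the general case.
\end{proof}

Let us now define our matrices:

\begin{definition}\label{system}
A system consists of finite $\F$-vector spaces $X,Y$, an abelian group law $X_a$ on the set $X$ for each $a\in Y$, and an abelian group law $Y_j$ on the set $Y$ for each $j\in X$. For $Q:Y\times X\to\F$ we set
$$H^Q_{a\varphi,j\psi}=(-1)^{Q(a,j)}\varphi(j)\psi(a)$$
where $a\in Y$, $\varphi\in\widehat{X}_a$ index the rows, and $j\in X$, $\psi\in\widehat{Y}_j$ index the columns.
\end{definition}

This is a Hadamard matrix of size $N=|X|\cdot|Y|$. Indeed, in the scalar product of the rows $a\varphi$ and $a'\varphi'$, the sum over $\psi$ forces $a=a'$, and the sum over $j$ then forces $\varphi=\varphi'$. When the group laws are constant we obtain deformed Fourier matrices, as in \cite{bb2}.

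By a path we mean an infinite sequence $\omega=(j_0,a_1,j_1,a_2,\ldots)$, with $j_k\in X$ and $a_k\in Y$. Its differences are, for $k\geq1$:
$$\xi_k=j_k-j_{k-1}\ \text{ in }X_{a_k},\qquad\eta_k=a_{k+1}-a_k\ \text{ in }Y_{j_k}$$

The $X$-move by $h\in X$ keeps all the $a_k,\xi_k$ and replaces $j_0$ by the vector sum $j_0+h$. The $Y$-move by $h\in Y$ keeps all the $j_k,\eta_k$ and replaces $a_1$ by $a_1+h$. These rules define free actions of the vector spaces $X,Y$ on the paths. An orbit will mean an orbit of the group generated by all the moves.

A path is $p$-periodic if the sequences $(a_k),(j_k)$ have period $p$. With $p$ understood, we sum any function $Q$ on $Y\times X$ along such a path by setting:
$$Q(\omega)=\sum_{k=1}^p\big(Q(a_k,j_{k-1})+Q(a_k,j_k)\big)$$

\begin{definition}
An orbit is $p$-periodic if all its paths are. It is then called balanced if on this orbit $Q(\omega)$ is the sum of an $X$-invariant function and a $Y$-invariant function.
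\end{definition}

\begin{theorem}\label{orbits}
The moment $c_p(H^Q)$ is the number of balanced $p$-periodic orbits. Moreover:
\begin{enumerate}
\item If for every $p$ we have $Q(\omega)=0$ on all the $p$-periodic orbits, then $G_{H^Q}=G_{H^0}$.

\item If some $p$-periodic orbit is not balanced, then $c_p(H^Q)<c_p(H^0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
With $H=H^Q$ and with cyclic indices, the formula of $U$ gives:
\begin{equation}\label{gram}
T_p=N^{-p-1}BB^*,\qquad B_{r_1\ldots r_p,c_1\ldots c_p}=\prod_{k=1}^pH_{r_kc_{k-1}}\overline{H}_{r_kc_k}
\end{equation}

Write $r_k=a_k\varphi_k$ and $c_k=j_k\psi_k$. The $a_k,j_k$ form a $p$-periodic path $\omega$, and the above entry of $B$ is $(-1)^{Q(\omega)}\prod_k\overline{\varphi_k(\xi_k)}\psi_k(\eta_k)$. Consider the unitaries:
$$\Phi_{a\varphi,a'\xi}=\frac{\delta_{aa'}\varphi(\xi)}{\sqrt{|X|}},\qquad\Psi_{j\psi,j'\eta}=\frac{\delta_{jj'}\psi(\eta)}{\sqrt{|Y|}}$$

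With $\ell(\omega)=(a_k,\xi_k)_{k\leq p}$ and $\ell'(\omega)=(j_k,\eta_k)_{k\leq p}$ we obtain
$$B=N^{p/2}\,\overline{\Phi}^{\otimes p}A(\Psi^{\otimes p})^t,\qquad A=\sum_\omega(-1)^{Q(\omega)}e_{\ell(\omega),\ell'(\omega)}$$
with the sum taken over the $p$-periodic paths. Thus $T_p$ is conjugate to $N^{-1}AA^t$, by a unitary which does not depend on $Q$.

Each nonempty fiber of $\ell$ consists of the $p$-periodic paths in one $X$-orbit, so it has at most $|X|$ elements. The same goes for $\ell'$ and $Y$. By Cauchy-Schwarz:
$$\|A^t\zeta\|^2\leq|Y|\sum_\omega|\zeta(\ell(\omega))|^2\leq N\|\zeta\|^2$$

Let $f=\zeta\circ\ell$, extended by $0$ to the paths which are not $p$-periodic. The first inequality is an equality when $(-1)^Qf$ is $Y$-invariant. The second one is an equality when $\zeta$ is supported by the image of $\ell$, and $f$ is $X$-invariant. Therefore $\ker(T_p-1)$ is identified with the space of functions $f$ supported by the $p$-periodic paths, such that $f$ is $X$-invariant and $(-1)^Qf$ is $Y$-invariant.

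The support of such a function is a union of $p$-periodic orbits. On each of them the solutions form a line if the orbit is balanced, and vanish otherwise. This proves the moment formula, and (2) follows since for $Q=0$ all periodic orbits are balanced. Under the assumption in (1) the spaces $\ker(T_p-1)$ are the same for $Q$ and for $0$, and Proposition \ref{known} (1) applies.
\end{proof}

\section{Quiver models}

We now choose group laws for which the moves can be computed.

\begin{definition}\label{quiver}
A labelled quiver consists of finite sets of letters $S_X\sqcup S_Y$ and vertices $V_X\sqcup V_Y$, each split into two sides, and of arrows $v\xrightarrow{s}v'$. We require that $s,v'$ lie on one side and $v$ on the other, and that an arrow is determined by $v$ and $s$.

The associated system is $X=\F^{S_X\sqcup V_X}$, $Y=\F^{S_Y\sqcup V_Y}$, with coordinates denoted $s,w_v$ and basis vectors denoted $e_s,e_v$. The law of $Y_j$ is
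$$(a,a')\to a+a'+\sum_{v\xrightarrow{s}v',\ s\in S_Y}s(a)s(a')w_v(j)\,e_{v'}$$
and that of $X_a$ is defined symmetrically.
\end{definition}

The correction term is a symmetric bilinear map from the letter coordinates to the vertex coordinates. Thus we obtain abelian groups, with neutral element $0$ and exponent dividing $4$, and the matrices $H^Q$ have entries $\pm1,\pm i$.

A path can be viewed as a sequence of points of $Y\times X$:
$$\omega_0=(a_1,j_0),\quad\omega_1=(a_1,j_1),\quad\omega_2=(a_2,j_1),\quad\omega_3=(a_2,j_2),\quad\ldots$$

In this notation $Q(\omega)=\sum_{n=0}^{2p-1}Q(\omega_n)$. The coordinates become sequences $s(n),w_v(n)$. We set $ds(n)=s(n)+s(n-1)$, and for a sequence $f$ we let:
$$(I_sf)(n)=\sum_{k=1}^nds(k)f(k)$$

The letter increments define elements $g_n$ of the free product $\F^{S_X}*\F^{S_Y}$, by $g_0=1$ and $g_n=g_{n-1}\prod_ss^{ds(n)}$.

Let $\gamma$ be a word in the letters whose sides alternate. We denote by $\binom{g}{\gamma}\in\F$ the number of occurrences of $\gamma$ as a subsequence of a word representing $g$. This is unchanged by deleting a factor $ss$, or by swapping adjacent letters of the same side, so it depends only on $g$. We let $E_v$ be the span of the functions $\binom{\cdot}{\gamma}$, where $\gamma$ runs over the labels of the directed walks in the quiver which end at $v$. The empty walk is allowed, and gives the constant $1$.

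Since such a word is empty or ends on the side of $v$, we have:
\begin{equation}\label{invariance}
f(gs)=f(g)\quad\text{for $f\in E_v$ and $s$ on the side opposite to $v$}
\end{equation}

\begin{lemma}\label{moves}
Let $\theta_s,\tau_v$ be the moves by $e_s,e_v$.
\begin{enumerate}
\item $\tau_v$ adds $1$ to the sequence $w_v$. The move $\theta_s$ adds $1$ to the sequence $s$, and adds $I_sw_v$ to $w_{v'}$ for each arrow $v\xrightarrow{s}v'$. In particular, the $g_n$ are constant on orbits.

\item For $f\in E_v$, adding $f(g_n)$ to $w_v(n)$ for all $n$ is a composition of moves.

\item If all the $w_v$ vanish on $\omega$, then on each path of its orbit we have $w_v(n)=f_v(g_n)$, for some $f_v\in E_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By definition of $Y_{j_k}$ we have:
$$\eta_k=a_k+a_{k+1}+\sum_{v\xrightarrow{s}v',\ s\in S_Y}s(a_k)\big(s(a_k)+s(a_{k+1})\big)w_v(j_k)\,e_{v'}$$

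On the $Y$ side, the transformations in the statement preserve this expression and the $j_k$, and they add $e_v$ or $e_s$ to $a_1$. The $X$ side is the same.

(2) For an arrow $v\xrightarrow{s}v'$ and a walk $\gamma$ ending at $v$, the operator $I_s$ maps the sequence $\binom{g_n}{\gamma}$ to $\binom{g_n}{\gamma s}$. So if $\tau$ adds $\binom{g_n}{\gamma}$ to $w_v$, then $\theta_s\tau\theta_s\tau$ adds $\binom{g_n}{\gamma s}$ to $w_{v'}$. We conclude by induction on the length of the walk.

(3) By the same computation, the moves in (1) preserve this property.
\end{proof}

We will also need a way of imposing further conditions on periodic orbits. Given a system and a function $Z:Y\times X\to\F^d$, its extension by $Z$ is obtained by replacing $Y$ with $Y\times\F^d$. The new law at $j$ is the one for which $(a,b)\to(a,b+Z(a,j))$ is an isomorphism onto $Y_j\times\F^d$, and we keep $X_{(a,b)}=X_a$. We call the original system the base.

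\begin{lemma}\label{extension}
The moves of the extension project onto the moves of the base. They add to the sequence $(b_k)$ a sequence depending only on the projected path.

A $p$-periodic path of the extension has $p$-periodic orbit if and only if its projection has a $p$-periodic orbit, on which $Z(\omega)$ is $Y$-invariant.
\end{lemma}

\begin{proof}
The $X$-moves do not change the $b_k$. The $Y$-moves preserve the new component of $\eta_k$, which is:
\begin{equation}\label{new}
b_k+b_{k+1}+Z(a_k,j_k)+Z(a_{k+1},j_k)
\end{equation}

This gives the first assertions. By summing \eqref{new} over $p$ consecutive indices, we see that a $Y$-move between two paths with $p$-periodic projections preserves $b_k+b_{k+p}+Z(\omega)$. This gives the last assertion.
\end{proof}

\section{Counter machines}

In this section we translate the halting problem into linear equations. Consider the following groups, generated by involutions:
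$$F=\langle x\rangle*\langle y,z\rangle=\mathbb Z_2*\mathbb Z_2^2,\qquad D=\langle x\rangle*\langle y\rangle=\mathbb Z_2*\mathbb Z_2$$

Let $g\to\bar{g}$ be the morphism $F\to D$ which erases $z$. For $d\in D$, let $\delta_d$ be the indicator function of $\{g\,|\,\bar{g}=d\}$. For $m\in D/\langle y\rangle$, let $\sigma_m(g)\in\F$ count the factorizations $g'zg''$ of a word for $g$ with $\bar{g}'\in m$. This does not depend on the word.

The $\delta_d$ and $\delta_d\sigma_m$ will be called lamp functions, since they factor through a lamplighter quotient of $F$. Functions on a group are always extended linearly to its group algebra.

\begin{definition}
A linear problem consists of finitely many unknowns $C_\alpha\in\F[F\times F]$, one of which is denoted $C_*$, and of finitely many equations
\begin{equation}\label{equation}
\sum_{\alpha\in J}C_\alpha+\sum_{\alpha\in J'}C_\alpha s=0
\end{equation}
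each involving one of the six generators $s$ of $F\times F$. A weak solution is a family $(C_\alpha)$ for which the left hand sides are annihilated by $f_1\otimes f_2$, for all lamp functions $f_1,f_2$.
\end{definition}

A two-counter machine has finitely many states, including an initial state $q_0$ and a different final state $q_1$. Each state $q\neq q_1$ carries one instruction, concerning a counter $k\in\{1,2\}$. The instruction is either ``increment counter $k$ and go to $q'$'', or ``if counter $k$ is positive, decrement it and go to $q'$, otherwise go to $q''$''. The machine starts with both counters at $0$, and we may assume that it clears them before entering $q_1$. Whether it halts is undecidable \cite{min}.

\begin{proposition}\label{machine}
From a two-counter machine one can compute a linear problem with the following properties, where $\varepsilon$ is the augmentation:
\begin{enumerate}
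\item If the machine halts, there is a solution with $C_*=1$.

\item If there is a weak solution with $\varepsilon(C_*)=1$, the machine halts.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t=xy+yx$ and $\nu=1+z$, and let $t_k,\nu_k$ be their copies in the two factors of $\F[F\times F]$. In the free left module with basis $(e_q)$, we define vectors $m_\alpha$ as follows. An increment instruction gives $e_q+t_ke_{q'}$. A decrement instruction gives two vectors, $t_ke_q+e_{q'}$ and $\nu_k(e_q+e_{q''})$. Finally, $m_*=\nu_1\nu_2(e_{q_0}+e_{q_1})$. Consider the equation:
\begin{equation}\label{syzygy}
\sum_\alpha C_\alpha m_\alpha=0
\end{equation}

Its coordinates are sums of terms $C_\alpha s_1\ldots s_l$. By introducing a new unknown for each partial product, we turn it into a linear problem. This problem is equivalent to \eqref{syzygy}, for unknowns taken in any right module.

(1) Represent the configuration $(q,n_1,n_2)$ by $\nu_1t_1^{n_1}\nu_2t_2^{n_2}e_q$. The sum of a configuration and of its successor is a left multiple of some $m_\alpha$, with $\alpha\neq*$. Along a halting computation these sums add up to $m_*$.

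(2) Let $\mathcal M$ be the vector space having as basis a symbol $o$ and the cosets $[d]\in\langle y\rangle\backslash D$. This is a right $F$-module, by:
$$ox=oy=o,\qquad oz=o+[1],\qquad[d]g=[d\bar{g}]$$

We have $og=o+\sum_m\sigma_m(g)[m^{-1}\bar{g}]$. Thus on any finite subset of $F$ the coordinates of $og$ are sums of lamp functions. It follows that a weak solution gives a true solution $(o\otimes o)C_\alpha$ of \eqref{syzygy}, in the module $\mathcal M\otimes\mathcal M$.

The span of the $[d]$ is free of rank one over the Laurent polynomials in $xy$. So it is free over $\F[t]$, with basis $[1],[xy]$. Let $\rho:\mathcal M\to\F[t]$ be the coordinate along $[1]$ in this basis, with $\rho(o)=0$. Then $\rho(\mathsf ct)=\rho(\mathsf c)t$ for all $\mathsf c\in\mathcal M$, while $\rho(\mathsf c\nu)$ is a constant, namely the coefficient of $o$ in $\mathsf c$.

We apply $\rho\otimes\rho$ to \eqref{syzygy}. Since $\varepsilon(C_*)=1$, the term of index $*$ becomes $e_{q_0}+e_{q_1}$. The other terms become $\F[t_1,t_2]$-multiples of the vectors $e_q+t_ke_{q'}$ and $t_ke_q+e_{q'}$, and multiples of $e_q+e_{q''}$ by polynomials not involving $t_k$. Now read $t_1^{n_1}t_2^{n_2}e_q$ as the configuration $(q,n_1,n_2)$. We have written $e_{q_0}+e_{q_1}$ as a sum of terms of the form ``configuration plus successor''.

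The linear form which counts the configurations leading to $(q_1,0,0)$ vanishes on each such term. So it takes the value $1$ on $(q_0,0,0)$, and the machine halts.
\end{proof}

The lamp functions can be produced by a small quiver. The counter quiver has letters $x\in S_X$ and $y,z\in S_Y$, vertices $1,4\in V_X$ and $2,3\in V_Y$, and arrows:
$$1\xrightarrow{y}2,\qquad2\xrightarrow{x}1,\qquad1\xrightarrow{z}3,\qquad3\xrightarrow{x}4,\qquad4\xrightarrow{y}3$$

It defines spaces $E_1,\ldots,E_4$ of functions on $F$. Let $E_0$ be the space of functions which factor through the abelianization $\mathbb Z_2^3$ of $F$.

\begin{lemma}\label{lamps}
On any finite subset of $F$, each lamp function agrees with an element of the span of $E_0E_2E_3$, and also with an element of the span of $E_0E_1E_4$.
\end{lemma}

\begin{proof}
We restrict all functions to the given finite subset. The alternating monomials in $1+x$ and $1+y$ form a basis of $\F[D]$, and the coordinates of $d\in D$ in this basis are the $\binom{d}{\gamma}$. Thus any function on $D$ can be written as $f=\sum_\gamma f_\gamma\binom{\cdot}{\gamma}$, where $f_\gamma$ is the value of $f$ on the corresponding monomial. If $f$ is invariant under $x$ or $y$ on the right, or on the left, then $f_\gamma=0$ for the words which end, or begin, with that letter.

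It follows that $E_1$ contains all functions of $\bar{g}\langle y\rangle$, and $E_2$ contains all functions of $\bar{g}\langle x\rangle$. The two elements of such a coset are separated by $E_0$, so $\delta_d$ belongs to both $E_0E_1$ and $E_0E_2$.

For the walks passing through the arrow labelled $z$, we use:
$$\binom{g}{\gamma z\gamma'}=\sum_{g=g'zg''}\binom{\bar{g}'}{\gamma}\binom{\bar{g}''}{\gamma'}$$

With $\gamma'$ empty, and by expanding the indicator of $m$ in the $\binom{\cdot}{\gamma}$, we get $\sigma_m\in E_3$. This proves the first assertion.

The walks of this type ending at $4$ are those where $\gamma'$ begins and ends with $x$. The indicator of $D\setminus\langle y\rangle$ vanishes at $1$ and is invariant under $y$ on both sides, so its expansion uses only such words. Hence $E_4$ contains the function which equals $\sigma_m(g)$ when $\bar{g}\notin m$, and $0$ otherwise. This gives $\delta_d\sigma_m$ for $d\notin m$. The remaining case, $d\in m$, follows from $\sum_m\sigma_m\in E_0$.
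\end{proof}

\section{Amenable subfactors}

We fix a machine, and the linear problem given by Proposition \ref{machine}. A test $\beta$ is a pair formed by one of its equations \eqref{equation}, and a function $f:\F^6\to\F$ of six coordinates indexed by the generators of $F\times F$.

\begin{definition}\label{main}
The base quiver consists of two copies of the counter quiver, together with the following letters, which label no arrows:
\begin{enumerate}
\item For each index $\alpha$ of an unknown, and for one extra index $\alpha=0$, a letter on each side. We let $\kappa_\alpha$ be the product of these two coordinates.

\item For each test $\beta$, a letter $r_\beta\in S_Y$.
\end{enumerate}
For a test $\beta$, with data $J,J',s,f$, we define a function on $Y\times X$ by
$$P_\beta=\kappa_0\Big(f\sum_{\alpha\in J}\kappa_\alpha+f^s\sum_{\alpha\in J'}\kappa_\alpha\Big)\prod_vw_v$$
where $f$ is evaluated on the six counter letters, $f^s$ is $f$ with the coordinate $s$ flipped, and $v$ runs over the four vertices on the side opposite to $s$.

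We extend the base system by $Z=(r_\beta P_\beta)_\beta$. For this extension we set $H=H^0$ and $H'=H^Q$, where $Q=\kappa_0\kappa_*$.
\end{definition}

The matrices $H,H'$ are computable from the machine, and have entries $\pm1,\pm i$. In what follows, $g_n$ stands for its image in $F\times F$.

\begin{proposition}\label{loops}
If the machine does not halt, then $G_H=G_{H'}$.
\end{proposition}

\begin{proof}
Consider a $p$-periodic orbit of the extension, and let $O$ be its projection. By Lemma \ref{extension}, $Z(\omega)$ is $Y$-invariant on $O$. The move $\theta_{r_\beta}$ adds $P_\beta(\omega)$ to its component of index $\beta$. Therefore $P_\beta(\omega)=0$, for all $\omega\in O$ and all $\beta$.

Fix $\omega\in O$, and define:
$$C_\alpha=\sum_{n=0}^{2p-1}\kappa_0(\omega_n)\kappa_\alpha(\omega_n)\,g_n$$

We claim that this is a weak solution. Consider a test $\beta$, and choose $f_v\in E_v$ for each of the four vertices in $P_\beta$. By Lemma \ref{moves} (2) we can add $f_v(g_n)$ to $w_v(n)$, for any subset of these vertices, while staying in $O$. Summing the $16$ resulting identities $P_\beta=0$ replaces $\prod_vw_v(n)$ by $\prod_vf_v(g_n)$.

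The letter coordinates at time $n$ are those at time $0$, plus the abelianization of $g_n$. Thus $f(\omega_n)=f_0(g_n)$ and $f^s(\omega_n)=f_0(g_ns)$, where $f_0$ ranges over $E_0\otimes E_0$ as $f$ varies. Also $f_v(g_n)=f_v(g_ns)$, by \eqref{invariance}. Our identity therefore reads:
$$\Big(f_0\prod_vf_v\Big)\Big(\sum_{\alpha\in J}C_\alpha+\sum_{\alpha\in J'}C_\alpha s\Big)=0$$

The four vertices are either the copies of $2,3$, or the copies of $1,4$. In both cases Lemma \ref{lamps} proves the claim.

By Proposition \ref{machine} (2) we get $Q(\omega)=\varepsilon(C_*)=0$, and Theorem \ref{orbits} (1) applies.
\end{proof}

\begin{proposition}\label{halts}
If the machine halts, then $c_p(H')<c_p(H)$ for some $p$.
\end{proposition}

\begin{proof}
Let $(C_\alpha)$ be a solution with $C_*=1$. Let $L=F\times F\times\prod_{\alpha\neq0}L_\alpha$, where $L_\alpha=\mathbb Z_2^2$ is generated by the two letters of index $\alpha$. Let $L_X,L_Y\subset L$ be the subgroups generated by the letters of each side. There is a connected bipartite graph with edge set $L$, in which the edge $l$ joins the vertices $lL_X$ and $lL_Y$.

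For $g\in F\times F$ the set $gL_\alpha$ is a $4$-cycle of this graph. Add these cycles modulo $2$, over all $\alpha$ and all $g$ in the support of $C_\alpha$. By connectedness there is a closed walk whose edges, counted modulo $2$, give this sum. We may assume that it starts from the vertex $L_Y$ along the edge $1$.

Let $2p$ be the length of this walk. By repeating it, taking the abelianizations of its edges as letter coordinates, and setting all other coordinates to $0$, we get a $p$-periodic path $\omega$ of the base.

Let $\omega'$ be in the orbit of $\omega$. By Lemma \ref{moves}, its letter coordinates differ from those of $\omega$ by constants, and its vertex coordinates are of the form $f_v(g_n)$ with $f_v\in E_v$. Hence $\omega'$ is $p$-periodic, and $\kappa_0,r_\beta$ are constant along it. Given a test $\beta$, the value of $f\prod_vw_v$ at time $n$ is $\tilde{f}(g_n)$, for some function $\tilde{f}$ on $F\times F$. By \eqref{invariance}, the value of $f^s\prod_vw_v$ is then $\tilde{f}(g_ns)$. The sum of $\kappa_{\alpha'}$ over a cycle $gL_\alpha$ is $\delta_{\alpha\alpha'}$, so we obtain:
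$$P_\beta(\omega')=\kappa_0\,\tilde{f}\Big(\sum_{\alpha\in J}C_\alpha+\sum_{\alpha\in J'}C_\alpha s\Big)=0,\qquad Q(\omega')=\kappa_0\,\varepsilon(C_*)=\kappa_0$$

Thus $Z(\omega')=0$ on the orbit. By Lemma \ref{extension}, the lift of $\omega$ with $b_k=0$ has a $p$-periodic orbit.

Consider now the four paths obtained from this lift by adding constants to the two letters of index $0$. All the $r_\beta$ vanish along them, and hence so does $Z$. By \eqref{new} these paths form a square, whose sides are alternately $X$-moves and $Y$-moves. On a balanced orbit the values of $Q$ at the corners of such a square add up to $0$. Here they add up to $1$, so Theorem \ref{orbits} (2) applies.
\end{proof}

It remains to estimate the return probabilities:

\begin{proposition}\label{amenable}
The quantum groups $G_H,G_{H'}$ are coamenable.
\end{proposition}

\begin{proof}
Fix $K\geq2$, and let $\mathcal P$ be the set of paths of the extension such that both components of $\bar{g}_n\in D\times D$ have length at most $K$, for all $n$. This set is invariant under the moves. We first show that the group $\Gamma$ generated by the moves on $\mathcal P$ is finite.

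For an alternating word $s_1\ldots s_l$ in the letters $x,y$ of one counter, we have:
$$(I_{s_l}\ldots I_{s_1}f)(n)=\sum_{k=1}^nds_1(k)f(k)\binom{\bar{g}_k^{-1}\bar{g}_n}{s_2\ldots s_l}$$

On $\mathcal P$ this vanishes when $l>2K+1$. A directed walk in the counter quiver uses $z$ at most once, so only finitely many walks give a nonzero composition of the operators $I_s$.

By Lemma \ref{moves} (1), a composition of moves acts on the base by a translation of the letter coordinates, and by an affine map of the vertex sequences. The linear part of this map is a sum of compositions of the $I_s$ along directed walks, and its constant part is such a sum applied to the sequence $1$. So $\Gamma$ acts on the projection of $\mathcal P$ through a finite group. The kernel of this action is abelian of exponent at most $2$, by Lemma \ref{extension}. It is finitely generated, being of finite index in $\Gamma$, so it is finite. Thus $\Gamma$ is finite.

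The moves act as well on the set $\mathcal P_n$ of initial segments $\omega=(j_0,a_1,\ldots,a_n,j_n)$ of paths in $\mathcal P$. We define the type of $\omega$ by recording, for each $\gamma\in\Gamma$, the first and last points of $\gamma\omega$ in $Y\times X$, and the sum of $Q$ over its $2n$ points. There are at most $(2N^2)^{|\Gamma|}$ types. If $\omega,\omega'$ have the same type, then
$$(j_0,a_1,\ldots,a_n,j_n=j_n',a_n',\ldots,a_1',j_0'=j_0)$$
is one period of a $2n$-periodic path, whose differences $\eta$ at the two junctions are $0$. The same is true for $\gamma\omega,\gamma\omega'$, so the moves act on this path by acting on its two halves. Its orbit is therefore $2n$-periodic, has at most $|\Gamma|$ elements, and satisfies $Q=0$. By Theorem \ref{orbits} and Cauchy-Schwarz:
$$c_{2n}(H)\geq c_{2n}(H')\geq\frac{|\mathcal P_n|^2}{|\Gamma|\,(2N^2)^{|\Gamma|}}$$

There are $|X|N^n$ segments in all. Along a uniformly random one, each component of $\bar{g}_k$ is multiplied alternately by uniform elements of $\langle x\rangle$ and $\langle y\rangle$. This describes two independent simple random walks on the line whose edges are the elements of $D$. The probability that both stay within distance $K$ for $2n$ steps is at least a constant times $\lambda_K^n$, where $\lambda_K\to1$ as $K\to\infty$. Hence $\limsup c_p^{1/p}=N$ for both matrices, and Proposition \ref{known} (3) applies.
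\end{proof}

We can now prove Theorem A:

\begin{theorem}\label{undecidable}
For the matrices in Definition \ref{main}, the quantum groups $G_H,G_{H'}$ are coamenable, and the following are equivalent:
\begin{enumerate}
\item The machine does not halt.

\item $G_H=G_{H'}$, as quantum subgroups of $S_N^+$.

\item The standard invariants of $R_H\subset R$ and $R_{H'}\subset R$ are isomorphic.

\item The subfactors $R_H\subset R$ and $R_{H'}\subset R$ are isomorphic.

\item $\mu_H=\mu_{H'}$.
\end{enumerate}
In particular, none of the relations {\rm(2)-(5)} is decidable.
\end{theorem}

\begin{proof}
Coamenability is Proposition \ref{amenable}, and by Proposition \ref{known} (3), (4) it gives $(3)\iff(4)$. The implication $(1)\implies(2)$ is Proposition \ref{loops}. The implications $(2)\implies(3)\implies(5)$ follow from Proposition \ref{known} (2). Finally, $(5)\implies(1)$ is Proposition \ref{halts}.
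\end{proof}

Since each moment is computable, it follows that the number of moments needed to distinguish the Kesten measures of these matrices has no computable bound in terms of $N$. One can also apply the theorem to a machine searching for a contradiction in ZFC. If ZFC is consistent, this gives two spin model subfactors which are isomorphic, but not provably so in ZFC.

\section{Property (T)}

We now consider the oriented $4$-cycle, with vertices $k\in\mathbb Z_4$ and arrows $k-1\xrightarrow{s_k}k$. The even vertices and letters are on the $Y$ side, and the odd ones on the $X$ side. Here $|X|=|Y|=16$, and by listing the characters we find that $H=H^0$ has entries
\begin{equation}\label{explicit}
\prod_{k\in\mathbb Z_4}(-1)^{\alpha_ks_k+\beta_kw_k}\,i^{\,\beta_ks_kw_{k-1}}
\end{equation}
with all variables in $\{0,1\}$. The rows are indexed by $(s_k,w_k)$ for $k$ even and $(\alpha_k,\beta_k)$ for $k$ odd, and the columns by the remaining eight variables.

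Let $\mathcal H_m$ be the Hilbert space having as basis the segments $(j_0,a_1,\ldots,a_{m+1},j_{m+1})$. The moves act on it by permutations. For each linear form $\lambda$ on $Y\times X$ we have also a sign operator, which multiplies a segment by $(-1)^{\lambda(a_1+a_{m+1},\,j_0+j_{m+1})}$. Let $\Lambda$ be the group generated by the moves and the sign operators, acting on $\bigoplus_{m\geq0}\mathcal H_m$.

\begin{lemma}\label{kazhdan}
The group $\Lambda$ is infinite, and has property {\rm(T)}.
\end{lemma}

\begin{proof}
The functions $\binom{\cdot}{\gamma}$ are pairwise distinct, so $\Lambda$ is infinite by Lemma \ref{moves} (2).

Let $\mathcal A$ be the path algebra of the quiver over $\F$. Once the letter increments of a segment are fixed, $\mathcal A$ acts on its vertex sequences $w=(w_k)$, with the arrows acting by the operators $I_{s_k}$. For $A\in\mathcal A$, let $\tau(A)$ be the translation of $w$ by $A\mathbf 1$, where $\mathbf 1$ has all entries equal to $1$. Let $\sigma(A)$ be the multiplication by $(-1)^{\partial(Aw)}$, where $\partial w$ is the sum of the first and last values of the four sequences.

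Let $M\subset\mathcal A^\times$ be generated by the elements $1+e$, where $e$ is an arrow. It acts on $w$ linearly, and for $g\in M$ we have:
$$g\tau(A)g^{-1}=\tau(gA),\qquad g\sigma(A)g^{-1}=\sigma(Ag^{-1})$$

Let $\mathcal Z$ be the group generated by the translations of the letter coordinates alone, and by the signs depending only on the letter increments. It commutes with all the above operators, and contains the commutators $[\tau(A),\sigma(A')]$. By Lemma \ref{moves} (1), modulo $\mathcal Z$ the group $\Lambda$ is generated by $M$, and by the values of $\tau,\sigma$ on the vertex idempotents. These idempotents generate $\mathcal A$ both as a left and as a right $M$-module. Thus $\Lambda/(\Lambda\cap\mathcal Z)$ is a quotient of $(\mathcal A\oplus\mathcal A)\rtimes M$.

By mapping the arrows to $e_{21},e_{32},e_{43},te_{14}$, we identify $\mathcal A$ with the ring of matrices in $M_4(\F[t])$ which are lower triangular modulo $t$. A directed walk of length at least $2$ with distinct endpoints can be cut at a vertex different from both of them. By taking commutators, it follows that $M$ contains $1+A$ for every walk $A$ with distinct endpoints. So $M$ contains all elementary matrices with off-diagonal entry in $t\F[t]$. These generate a subgroup of finite index in $SL_4(\F[t])$, by \cite{bms}, \cite{tit}.

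With $\mathbb K=\F((t^{-1}))$, the group $(\mathcal A\oplus\mathcal A)\rtimes M$ is therefore a lattice in:
$$\big(M_4(\mathbb K)\oplus M_4(\mathbb K)\big)\rtimes SL_4(\mathbb K)$$

The normal subgroup is a sum of copies of $\mathbb K^4$ and of its dual. By Mautner's lemma, in a unitary representation it fixes every vector fixed by $SL_4(\mathbb K)$. So this group has property (T), and so do its lattices and their quotients \cite[Sections 1.4 and 1.7]{bhv}.

Finally, $\Lambda$ is generated by finitely many involutions, so its abelianization is finite. A central extension of a Kazhdan group with finite abelianization is a Kazhdan group \cite[Theorem 1.7.11]{bhv}.
\end{proof}

Recall from \cite{fim} that $\widehat{G}$ has property (T) when every $*$-representation of $\mathcal O(G)$ which has almost invariant vectors has a nonzero invariant vector. Here $\zeta$ is invariant if $u_{rr'}\zeta=\delta_{rr'}\zeta$ for all $r,r'$. The following result contains Theorem B:

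\begin{theorem}\label{rigid}
For the matrix \eqref{explicit}, the quantum group $\widehat{G}_H$ is infinite and has property {\rm(T)}. The subfactor $R_H\subset R$ has infinite depth, and its standard invariant has property {\rm(T)}.
\end{theorem}

\begin{proof}
We first realize $\Lambda$ by matrices over $\mathcal O(G_H)$. Let $v=\Phi^*u\Phi$, with $\Phi,\Psi$ as in the proof of Theorem \ref{orbits}. We have
$$(U_{a\varphi,a'\varphi'})_{j\psi,j'\psi'}=\frac{1}{N}\,\varphi(j-j')\,\overline{\varphi'(j-j')}\;\overline{\psi(a'-a)}\,\psi'(a'-a)$$
with the four differences taken in $X_a,X_{a'},Y_j,Y_{j'}$ respectively. After conjugating $\pi$ by $\overline{\Psi}$, the entry $(j\eta,j'\eta')$ of $\pi(v_{a\xi,a'\xi'})$ is thus $1$ if these differences are $\xi,\xi',\eta,\eta'$, and is $0$ otherwise.

We code a segment by the triple $(j_0,a_1,j_{m+1})$ and by the list $(j_k,\eta_k)_{1\leq k\leq m}$. This identifies $\mathcal H_m$ with $\mathbb C^{X\times Y\times X}\otimes(\mathbb C^N)^{\otimes m}$. An $X$-move is characterized by the fact that it displaces $j_{k-1}$ and $j_k$ by the same element of $X_{a_k}$, for each $k$. So $\pi^{\otimes m}(v_{a\xi,a'\xi'})$ performs on the list the $X$-move with $a_1=a$ and initial displacement $\xi$, provided that $a_{m+1}=a'$ and that the final displacement is $\xi'$. Otherwise it gives $0$.

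It follows that the $Y$-moves, the $X$-moves and the sign operators are the images under $id\otimes\pi^{\otimes m}$ of the following elements, which do not depend on $m$:
\begin{gather*}
\sum_{jal}e_{(j,a+h,l),(j,a,l)}\otimes1\\
\sum_{jaa'll'}e_{(j+h,a,l'),(j,a,l)}\otimes v_{(a,(j+h)-j),(a',l'-l)}\\
\sum_{jaa'l}(-1)^{\lambda(a+a',\,j+l)}e_{(j,a,l),(j,a,l)}\otimes v_{a0,a'0}
\end{gather*}

Here the differences in the second line are taken in $X_a$ and $X_{a'}$. Since the $\pi^{\otimes m}$ separate points, these elements are unitaries, and generate a copy of $\Lambda$. For the same reason, we have $v_{a\xi,a'\xi'}v_{a0,a0}=0$ when $a'\neq a$.

If $G_H$ were finite, finitely many of the $\pi^{\otimes m}$ would separate points. Then $\Lambda$ would be a group of signed permutation matrices of finite size, contradicting Lemma \ref{kazhdan}.

Consider now a representation of $\mathcal O(G_H)$ with almost invariant unit vectors $\zeta_n$. The vector $\Omega=\sum_{ja}e_{(j,a,j)}$ is fixed by $\Lambda$ in $\mathcal H_0$, that is, after applying the counit. Thus the vectors $\Omega\otimes\zeta_n$ are almost invariant under $\Lambda$. By Lemma \ref{kazhdan}, their distance to the invariant vectors tends to $0$. So there is a $\Lambda$-invariant vector $\Xi=(\Xi_{jal})$ with $\sum_{ja}\Xi_{jaj}\neq0$.

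By averaging the sign operators over $\lambda$, we see that $\Xi_{jal}=0$ for $l\neq j$, and that $v_{a0,a0}$ fixes $\Xi_{jaj}$. Invariance under the $Y$-moves shows that $\Xi_j=\Xi_{jaj}$ does not depend on $a$. Invariance under the $X$-moves then gives:
$$v_{a\xi,a\xi}\,\Xi_j=\Xi_{j'}\qquad\text{whenever }j'-j=\xi\text{ in }X_a$$

Hence the nonzero vector $\sum_j\Xi_j$ is fixed by all diagonal entries of $v$. Since $v$ is unitary, this vector is invariant, and so $\widehat{G}_H$ has property (T).

Finally, $G_H$ is of Kac type, so property (T) passes to its representation category, and from there to the standard invariant. See \cite{ara}, \cite{pva}. The depth is infinite because $G_H$ is infinite.
\end{proof}

We end with a consequence for the states $\int^m=(tr\circ\pi)^{*m}$, which are used in \cite{bb2} to approximate the Haar state. Here they converge at a rate which does not depend on the degree:

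\begin{proposition}
For the matrix \eqref{explicit} there is $\lambda<1$ such that
$$\left|\int^mu_{r_1r_1'}\ldots u_{r_pr_p'}-\int_{G_H}u_{r_1r_1'}\ldots u_{r_pr_p'}\right|\leq\lambda^m$$
for all $m,p\geq1$ and all choices of the indices.
\end{proposition}

\begin{proof}
Since $N-\chi=\sum_r(1-u_{rr})$, property (T) gives $\lambda<1$ such that in every representation the spectrum of $\chi/N$ lies in $[0,\lambda]\cup\{1\}$. With $B$ as in \eqref{gram}, the formula of $U$ gives $\pi^{\otimes p}(\chi/N)=N^{-p-1}B^*B$, and this matrix has the same spectrum as $T_p$. Thus $T_p^m$ is within $\lambda^m$ in norm of the projection onto $\ker(T_p-1)$. The two integrals in the statement are corresponding entries of these two matrices.
\end{proof}

\end{document}
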